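# Area Inequalities with Scalar Curvature over Aspherical Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed oriented $n$-manifold with $Sc(X)\ge\sigma>0$. We show that every integer 2-dimensional homology class of $X$ which is dual to a cohomology class of a finite dimensional aspherical space is a sum of classes of spheres of area at most $8\pi/\sigma$. The constant is sharp, and the extremal manifolds are covered by $S^2\times\mathbb R^{n-2}$. There is no assumption on spin, on the dimension or on largeness of the aspherical space.

This proves Gromov's Conjecture A on Schoen–Yau–Schick manifolds for all finite dimensional aspherical spaces. For infinite dimensional ones the conjecture is false.

## 1. Statement of the Inequalities

Throughout, $X$ is a closed connected oriented Riemannian $n$-manifold. A *finite dimensional aspherical space* $K$ is a space homotopy equivalent to a countable finite dimensional CW complex with contractible universal covering. All aspherical manifolds, closed or open, are of this kind. So are all locally finite, finite dimensional polyhedra with complete metrics of non-positive curvature.

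Given a continuous map $A:X\to K$ and $h\in H^{n-m}(K;\mathbb Z)$, let
$$A^\perp(h)=A^*(h)\frown[X]\in H_m(X;\mathbb Z).$$
For $c\in H_2(X;\mathbb Z)$, let $area(c)$ be the infimum of the areas of the smooth maps $S^2\to X$ which represent $c$. It is infinite if $c$ is not spherical.

**$\frac{8\pi}{\sigma}$-Inequality.** *Let $Sc(X)\ge\sigma>0$, let $K$ be a finite dimensional aspherical space, and let $h\in H^{n-2}(K;\mathbb Z)$. Then, for every $A:X\to K$,*
$$A^\perp(h)=c_1+\dots+c_l,\qquad area(c_i)\le\frac{8\pi}{\sigma}.\tag*{$[\circ\le\frac{8\pi}\sigma]$}$$

**Rigidity.** *If $A^\perp(h)$ is not a sum of classes with $area<8\pi/\sigma$, then the universal covering of $X$ is isometric to $S^2\times\mathbb R^{n-2}$, where $S^2$ is the round sphere with $Sc=\sigma$.*

The products $S^2\times\mathbb T^{n-2}$ show that the constant is sharp.

In §11.11 of [Gr 2018], a manifold $X$ is called *SYS (Schoen–Yau–Schick) over* $h\in H^{n-2}(K;\mathbb Z)$ if $A^\perp(h)$ is non-spherical for some $A$. Conjecture A of that paper says that such an $X$ has no metric with $Sc>0$ if $K$ is aspherical and $h$ is non-torsion. It is proved there for smooth complete $K$ of non-positive curvature.

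**Solution of Conjecture A in Finite Dimensions.** *If $X$ is SYS over an integer class, torsion or not, in a finite dimensional aspherical space, then $X$ admits no metric with $Sc>0$.*

This is immediate from $[\circ\le\frac{8\pi}\sigma]$.

*Examples.* (a) Let $Y$ be Schick's 5-manifold [Sch 1998] and let $N$ be any closed oriented aspherical manifold. Then $Y\times N$ is SYS over the fundamental class of $\mathbb T^3\times N$, so it has no metric with $Sc>0$. This product is rationally inessential.

(b) *Some restriction on $K$ is necessary.* Let $X=\mathbb RP^3\times\mathbb RP^3$ be included in $K=\mathbb RP^\infty\times\mathbb RP^\infty\times\mathbb T^4$. Let $h$ be the sum of the fundamental class of $\mathbb T^4$ and the product of the generators of the two groups $H^2(\mathbb RP^\infty;\mathbb Z)$. Then $h$ has infinite order. The class $A^\perp(h)=[\mathbb RP^1\times\mathbb RP^1]$ is non-spherical, since it survives in $H_2(K;\mathbb Z/2)$. Yet $X$ has $Sc>0$. So Conjecture A fails as literally stated.

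**Area Bounds without Spin.** *Let $N$ be a closed oriented aspherical manifold, let $m=2$ or $3$, and let $(F,A):X\to S^m\times N$ have non-zero degree, where $\dim N=n-m$. If $F$ is smooth and does not increase areas of surfaces, then*
$$\min Sc(X)\le m(m-1).$$
*For $m=2$, equality implies that $X$ is isometrically covered by $S^2\times\mathbb R^{n-2}$.*

No metric condition is imposed on $A$. All of the above follows from one statement, which extends the Schoen–Yau descent from products of 1-dimensional cohomology classes to arbitrary aspherical classes.

**Aspherical Descent Theorem.** *Let $Sc(X)\ge\sigma>0$ and let $A:X\to K$ be a map to a finite dimensional aspherical space. Let $h\in H^{n-m}(K;\mathbb Z)$, where $2\le m\le6$. For every $\varepsilon>0$ there are a closed oriented Riemannian $m$-manifold $\Sigma$, possibly empty or disconnected, and a smooth 1-Lipschitz map $f:\Sigma\to X$ with the following properties.*

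- *$f_*[\Sigma]$ equals $A^\perp(h)$ if $m=2$, and a positive multiple of $A^\perp(h)$ if $m>2$.*
- *All smooth functions $\psi$ on $\Sigma$ satisfy*
$$\int_\Sigma\frac{4(m+1)}{m}|\nabla\psi|^2+Sc(\Sigma)\psi^2\ \ge\ (\sigma-\varepsilon)\int_\Sigma\psi^2.\tag{1}$$

For $m\ge3$ and $\varepsilon<\sigma$, inequality (1) makes the conformal Laplacian of $\Sigma$ positive, so $\Sigma$ carries a metric with $Sc>0$.

### 1.1 On the Proofs: Sources and Limitations

**1. Earlier results.** For tori $K$, sphericity of $A^\perp(h)$ for the fundamental class $h$ is due to Schoen and Yau [SY 1979], [SY 2017]. The sharp area bound with rigidity is in [BBN 2010] for $n=3$ and in [Zhu 2020] for maps to $S^2\times\mathbb T^{n-2}$, $n\le7$. See [GZ 2024] for cubical versions.

For general aspherical spaces, [OAI 2026a] proves that manifolds with $Sc>0$ are rationally inessential, after [CL 2024] in dimensions 4 and 5. For spin manifolds, [MWXYZ 2026] proves the vanishing of the equivariant Dirac class. Neither statement bounds areas, and Conjecture A concerns torsion obstructions of the kind that Schick showed to be invisible to the Dirac index.

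**2. What is borrowed.** The main outside input is the local stretching theorem of the preprint [OAI 2026b]. It is quoted in §2 and not reproved.

The removal of singular sets by a weighted conformal blow-up in §3 follows the idea of Brendle and Wang [BW 2026]; see also [BZ 2026]. We give a full proof because we need to keep the sharp curvature bound, the areas and the homology class together.

Auxiliary parameter spaces come from §13 of [GL 1983] and §11.8 of [Gr 2018]; Rips complexes are used with them in [OAI 2026a]. Baas–Sullivan singularities were brought to scalar curvature by Jung and Führing [Fü 2013]. Here they are put in the parameter space, which is what makes the result integral.

**3. What is not proved.** We do not treat infinite dimensional $K$ with torsion free fundamental group. Nor do we settle the question from §3 of [Gr 2018], whether the spin condition can be dropped for area decreasing maps to $S^n$. We obtain this only for the factors $S^2$ and $S^3$ above.

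## 2. Widening Many Bands at Once

For a metric $g$ and a smooth function $t$, put $\mathcal D(g,t)=Sc(g)+2\Delta t-|\nabla t|^2$.

**Local Stretching Theorem** ([OAI 2026b], in the section "A compactly supported stretching step"). *Fix $d\ge2$ and $0<\delta<1/10$. There are constants $w_*,t_*\ge1$, depending only on $d$ and $\delta$, with the following property.*

*Let $g_0$ be a complete metric on a $d$-manifold without boundary, and let $g\ge g_0$ and $t\ge t_*$ be smooth. Let $E$ be compact and $E'$ closed, both non-empty, with $dist_{g_0}(E,E')\ge w_*$. Then for every $0<\eta<\delta$ there are smooth $g'\ge g$ and $t'\ge t$ such that $dist_{g'}(E,E')\ge1.004\,w_*$ and*
$$\mathcal D(g',t')\ge\mathcal D(g,t)+t'^2-t^2-e\,t'^2,\qquad e=\delta\,(\mathrm{tr}_gg_0-\mathrm{tr}_{g'}g_0)+\eta .$$

We need it in the iterated form below, which is also how it is used in [OAI 2026b].

**Widening Lemma.** *Let $(W,g)$ be a complete $d$-manifold with $Sc\ge\sigma$. Let $(E_\alpha,E'_\alpha)$ be finitely many pairs, $E_\alpha$ compact and $E_\alpha'$ closed, at distances $\ge\rho$. For every $L$ there are $g'\ge g$ and $t$ such that all these pairs are at $g'$-distances $\ge L$ and*
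$$\mathcal D(g',t)\ge\sigma-c_d/\rho^2,$$
*where $c_d$ depends only on $d$.*

*Proof.* Discard the pairs with an empty member. Take $\delta=1/(200(d+1))$ and $\sigma'=\sigma-t_*^2w_*^2/\rho^2$. Say that $(g,t)$, with $t\ge t_*$, is at stage $a$ if all the pairs are at distances $\ge aw_*$ and $\mathcal D\ge\sigma'+a^{-2}t^2$. The given metric with $t\equiv t_*$ is at stage $\rho/w_*$.

Let $g_0$ be the metric at stage $a$. Apply the theorem to the pairs one after another, with all metrics multiplied by $a^{-2}$ and with $\sum\eta\le\delta$. If $\mathcal D\ge\sigma'+ca^{-2}t^2$ with $c\le1$ before a step, then after it
$$\mathcal D\ge\sigma'+a^{-2}(ct^2+t'^2-t^2-et'^2)\ge\sigma'+(c-e)a^{-2}t'^2,$$
since $t'\ge t$. The traces telescope, so $\sum e\le\delta(d+1)=0.005$. As $0.995>1.004^{-2}$, we arrive at stage $1.004\,a$. Repeat finitely many times. QED.

## 3. Descent through Singular Bubbles

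For a $d$-dimensional manifold with a smooth function $\varphi$, put
$$S(g,\varphi)=Sc(g)-2\Delta\varphi-\frac d{d+1}|\nabla\varphi|^2 .$$
Then $S(g,-t)\ge\mathcal D(g,t)$. Integrating by parts and completing the square, we see that $S\ge\sigma$ implies
$$\int\frac{4(d+1)}d|\nabla\psi|^2+Sc\,\psi^2\ge\sigma\int\psi^2\tag2$$
for compactly supported $\psi$.

Let $Y$ be an oriented $d$-manifold without boundary and let $G:Y\to\mathbb R^{d-m}$ be continuous, with $\{|G|\le1\}$ compact. Let $[G]\in H_m(Y;\mathbb Z)$ be Poincaré dual to the pullback of the generator of $H^{d-m}(\mathbb R^{d-m},\mathbb R^{d-m}\setminus0)$. For smooth $G$, it is the class of the preimage of any regular value in the open unit ball.

**Cubical Descent Theorem.** *Let $2\le m\le6$ and $d\ge m$. Let $Y$, possibly incomplete, have $S(g,\varphi)\ge\sigma$. Let $G$ be locally Lipschitz, with $|dG|\le\varepsilon$ on the compact set $\{|G|\le1\}$. Then $[G]$ is represented by a closed oriented submanifold $\Sigma^m\subset Y$ which carries a metric $g_\Sigma\ge g|_\Sigma$ and a function $\varphi_\Sigma$ with*
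$$S(g_\Sigma,\varphi_\Sigma)\ge\sigma-C_d\,\varepsilon^2 .$$

Replace $G$ by a smooth approximation of $2G$ on $\{|G|<1\}$. This changes $\varepsilon$ by a bounded factor, so we may assume $G$ smooth. The case $d=m$ is trivial. The next four subsections reduce $d$ to $k=d-1$.

### 3.1 The Bubble

Choose regular values $r_-\in(\frac14,\frac38)$ and $r_+\in(\frac58,\frac34)$ of $|G|$. On the band $r_-<|G|<r_+$, let
$$\mu=-16\pi\varepsilon\,\tan\frac{\pi\big(|G|-\frac12(r_-+r_+)\big)}{r_+-r_-}.$$
Since $r_+-r_-\ge\frac14$,
$$\tfrac12\mu^2-2|\nabla\mu|\ge-128\pi^2\varepsilon^2.\tag3$$

Let $\Omega_0=\{|G|<\frac12\}$. Minimise
$$\int_{\partial\Omega}e^\varphi-\int(\chi_\Omega-\chi_{\Omega_0})\mu e^\varphi$$
among the sets of finite perimeter which agree with $\Omega_0$ outside a compact subset of the open band. Since $\mu\to\pm\infty$ at the two sides, a minimiser exists, and $\Sigma=\partial\Omega$ is a compact subset of the open band. (The existence argument in §3 of [CL 2024] works in all dimensions.)

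We use the standard regularity theory for almost minimal boundaries [Mag 2012], [Mor 2003]:

- $\Sigma$ is smooth away from a compact set $Z$ of Hausdorff dimension $\le k-7$, and $Z$ is empty for $k\le6$.
- Blow-ups of $\Sigma$, at arbitrary centres in $\Sigma$ and scales tending to zero, subconverge to area minimising boundaries in $\mathbb R^{k+1}$.
- Under this convergence, limits of singular points are singular.

On $\Sigma^\circ=\Sigma\setminus Z$, with outer normal $\nu$, we have $H+\partial_\nu\varphi=\mu$. For $u\in C_c^\infty(\Sigma^\circ)$, the second variation g<span></span>ives
$$\int e^\varphi|\nabla u|^2\ge\int e^\varphi\big(|II|^2+Ric(\nu,\nu)-\nabla^2\varphi(\nu,\nu)+\partial_\nu\mu\big)u^2 .$$
Put $\kappa=\frac{k+1}{k+2}$ and $T=Sc(\Sigma^\circ)-2\Delta\varphi-\kappa|\nabla\varphi|^2$, with derivatives taken along $\Sigma^\circ$. The Gauss equation reads
$$2|II|^2+2Ric(\nu,\nu)-2\nabla^2\varphi(\nu,\nu)=S(g,\varphi)-T+|II|^2+\mu^2-\frac{(\partial_\nu\varphi)^2}{k+2}.$$
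By Cauchy–Schwarz, $(\partial_\nu\varphi)^2=(\mu-H)^2\le(k+2)(\frac12\mu^2+\frac1kH^2)$. Also $H^2\le k|II|^2$. Together with (3), this yields
$$\int e^\varphi\big(2|\nabla u|^2+Tu^2\big)\ge\sigma_1\int e^\varphi u^2,\qquad\sigma_1=\sigma-128\pi^2\varepsilon^2.\tag4$$

### 3.2 A Potential for the Singular Set

Suppose $Z\neq\emptyset$, so $k\ge7$. Embed a compact neighbourhood of $\Sigma$ isometrically in a Euclidean space and use Euclidean distances. Constants in this subsection may depend on all the data.

**Covering Lemma.** *For $0<s\le R$, an $s$-separated subset of $Z$ has at most $C(R/s)^{k-6}$ points in any ball of radius $R$.*

*Proof.* Put $\alpha=k-6$. We claim that there are $\theta,R_0>0$ as follows. For $z\in Z$ and $R\le R_0$, the set $Z\cap\bar B(z,R)$ is covered by finitely many balls centred on $Z$ whose radii satisfy
$$\theta R\le R_i\le R/2,\qquad\sum R_i^\alpha\le R^\alpha.$$

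If not, take counterexamples with $\theta,R\to0$, rescale them by $1/R$ and pass to a limit. The singular set of the limit has zero $\alpha$-measure. Its part in the closed unit ball is therefore covered by finitely many open balls with $\sum(4R_i)^\alpha\le1$. These balls eventually cover the rescaled sets $Z\cap\bar B(z,R)$. Recentring them on $Z$ and doubling the radii gives a contradiction.

Now apply the claim repeatedly to every ball of radius $>s$. We end with radii in $(\theta s,s]$, hence with at most $(R/\theta s)^\alpha$ balls. Each contains a bounded number of $s$-separated points. Radii $R>R_0$ only affect $C$. QED.

Let $r(x)=dist(x,Z)$ and $\mathcal L=\Delta+\frac{k-2}{k+2}\langle\nabla\varphi,\nabla\,\cdot\,\rangle$ on $\Sigma^\circ$.

**Potential Lemma.** *There is a smooth function $\Phi$ on $\Sigma^\circ$ with*
$$c\,r^{-2}\le\Phi\le C\,r^{-2},\qquad-\mathcal L\Phi\ge c\,\Phi^2-C,\qquad c>0.$$

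*Proof.* For $s=1,\frac12,\frac14,\dots$, let $Z_s$ be a maximal $s$-separated subset of $Z$. Put $a=k-3$ and
$$\Phi(x)=\sum_s\sum_{z\in Z_s}s^{a-2}D^{-a/2},\qquad D=s^2+|x-z|^2 .$$
By the Covering Lemma $\sum_s\sum_zs^{a-2}\le C\sum_ss<\infty$, so the series converges smoothly off $Z$.

Group the points $z$ into dyadic shells around $x$. The Covering Lemma bounds the inner sum by $Cs\,r^{-3}$ for $s\le r$ and by $Cs^{-2}$ for $s>r$. Hence $\Phi\le Cr^{-2}$. A single term with $s$ comparable to $r$ and $|x-z|\le r+s$ gives $\Phi\ge cr^{-2}$.

The Euclidean mean curvature vector of $\Sigma^\circ$ and $\nabla\varphi$ are bounded. So $\mathcal LD\ge2k-C\sqrt D$, while $|\nabla D|^2\le4D$. Therefore
$$-\mathcal LD^{-a/2}\ge aD^{-a/2-1}\big(k-a-2-C\sqrt D\big)\ge\tfrac a2D^{-a/2-1}-C'.$$
Sum these inequalities and keep the same single term as above. This gives $-\mathcal L\Phi\ge cr^{-4}-C$, and the upper bound on $\Phi$ finishes the proof. QED.

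### 3.3 Blow-up with Negligible Loss of Curvature

For small $\tau>0$, let
$$w=1+\tau\Phi,\qquad g'=w\,g|_{\Sigma^\circ},\qquad\hat\varphi=\varphi-\tfrac{k-2}2\log w .$$
If $Z=\emptyset$, take $w=1$. Otherwise $\log r$ is proper on $\Sigma^\circ$ and has bounded $g'$-gradient. In either case $g'$ is complete and $w$ is proper.

Let $T'$ be defined as $T$, with the same $\kappa$, from $g'$ and $\hat\varphi$. The formulas for a conformal change give
$$wT'=T-\frac{\mathcal Lw}w+\Big(1-\frac{k-2}{k+2}\Big)|\nabla\log w|^2\ \ge\ T-\frac{\mathcal Lw}{w}.$$
Also $e^{\hat\varphi}dvol_{g'}=w\,e^\varphi dvol_g$. So (4) implies
$$\int e^{\hat\varphi}\big(2|\nabla u|_{g'}^2+T'u^2\big)dvol_{g'}\ge\int e^{\hat\varphi}\Big(\frac{\sigma_1}w-\frac{\mathcal Lw}{w^2}\Big)u^2dvol_{g'} .$$
Put $\xi=\tau\Phi/w$. By the Potential Lemma,
$$\frac{\sigma_1}w-\frac{\mathcal Lw}{w^2}\ge\sigma_1-\sigma_1\xi+\frac{c\,\xi^2}\tau-C\tau\ge\sigma_1-\Big(\frac{\sigma_1^2}{4c}+C\Big)\tau .$$
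Fix $\tau$ so that the right-hand side is at least $\sigma_2=\sigma_1-\varepsilon^2$.

From now on derivatives refer to $g'$. On every component of $\Sigma^\circ$ there is a positive function $v$ with
$$T'-2\,\frac{\Delta v+\langle\nabla\hat\varphi,\nabla v\rangle}v\ge\sigma_2 .$$
It is the first eigenfunction on a closed component, and is obtained by exhaustion as in [FCS 1980] on an open one. Put $\varphi'=\hat\varphi+\log v$. Since $\frac k{k+1}=2-\frac1\kappa$, we get
$$S(g',\varphi')\ge\sigma_2+\tfrac1\kappa\big|(1-\kappa)\nabla\hat\varphi+\nabla\log v\big|^2\ge\sigma-1300\,\varepsilon^2.\tag5$$

### 3.4 The Remaining Coordinates

Let $\Theta=G/|G|$, with values in $S^{d-m-1}$. Since $m\le6$, we have $\dim Z\le d-8<d-m-1$. So almost every $\theta$ lies outside $\Theta(Z)$ and is a regular value both of $\Theta$ and of $\Theta|_{\Sigma^\circ}$. (If $d=m+1$, then $Z=\emptyset$ and we take $\theta=1$.)

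Choose $s\in(0,\frac14)$ such that $s\theta$ is a regular value of $G$. Then $\bar\Omega\cap G^{-1}([s,1]\theta)$ is a compact oriented cobordism from $G^{-1}(s\theta)$ to $\Sigma^\circ\cap\Theta^{-1}(\theta)$. So the latter represents $[G]$.

Let $Y'=\{x\in\Sigma^\circ:\langle\Theta(x),\theta\rangle>0\}$, and let $G_1:Y'\to\theta^\perp=\mathbb R^{k-m}$ be twice the orthogonal projection of $\Theta$. Its zero set is $\Sigma^\circ\cap\Theta^{-1}(\theta)$. The set $\{|G_1|\le1\}$ is closed in $\Sigma^\circ$, and $|dG_1|_{g'}\le8\varepsilon w^{-1/2}$.

Since $\theta\notin\Theta(Z)$, there is $\zeta_0>0$ such that $|G_1|>e^{-\zeta_0}$ outside a compact subset of $\Sigma^\circ$. By completeness of $g'$, there is a smooth function $\zeta:\Sigma^\circ\to[0,\zeta_0]$ with $|d\zeta|_{g'}\le\varepsilon$ which vanishes on the compact set $\{w\le e^{2\zeta_0}\}$ and equals $\zeta_0$ outside a larger compact set.

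Put $G'=e^\zeta G_1$. Then $\{|G'|\le1\}$ is compact. On this set $|dG'|_{g'}\le9\varepsilon$, because $e^\zeta\le w^{1/2}$. With a suitable orientation, $[G']$ maps to $[G]$. By (5) and $g'\ge g$, induction applied to $(Y',g',\varphi',G')$ proves the Cubical Descent Theorem. QED.

## 4. Parameter Spaces with Positively Curved Ends

An integer homology class need not be represented by a manifold. It is, however, always represented by a manifold with singularities whose links can be shrunk without harm to the scalar curvature.

The complex bordism ring is polynomial on classes of manifolds $P_1,P_2,\dots$ with $\dim P_i=2i$. These can be taken to be disjoint unions of complex projective spaces and Milnor hypersurfaces, with suitable stable complex structures [St 1968]. Milnor hypersurfaces are projective bundles over projective spaces, so each $P_i$ has a metric $g_{P_i}$ with $Sc>0$.

By [Ba 1973], complex bordism with singularities $(P_i)$ is ordinary integer homology. Thus every class $z\in H_l(B_0,\partial B_0;\mathbb Z)$, for a compact manifold $B_0$, is represented by a smooth map $\beta:Q\to B_0$ of the following kind.

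- $Q$ is a compact oriented $l$-manifold with corners and faces $\partial_0Q,\partial_1Q,\dots$, and $\beta(\partial_0Q)\subset\partial B_0$.
- There are compatible splittings $\bigcap_{i\in I}\partial_iQ=Q(I)\times\prod_{i\in I}P_i$, where $P_0$ is a point.
- $\beta$ is constant along the factors $P_i$. It may also be taken constant along the collar directions near the faces.

By Thom's theorem [Th 1954], a positive multiple of $z$ is represented in this way with $\partial_0Q$ as the only face.

Attach infinite collars to all the faces, with coordinates $t_i\ge0$, where $t_i=0$ off the $i$-th collar. We get a manifold $\hat Q$ without boundary. Extend $\beta$ to it, constantly in the $t_i$.

**Collar Lemma.** *Let $Sc(X)\ge\sigma>0$, let $\delta>0$ and $\Lambda\ge1$, and fix a metric on $B_0$. There are a complete metric $g_{\hat Q}$ and smooth functions $\lambda\ge1$ and $s\in[0,1]$ on $\hat Q$ such that:*

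(a) *the metric $\lambda^2g_X+g_{\hat Q}$ on $X\times\hat Q$ has $Sc\ge\sigma-\delta$;*

(b) *$|d\beta|\le\delta$ and $|ds|\le\delta$;*

(c) *$s=0$ on $Q$, $s=1$ outside a compact set, and $\lambda\ge\Lambda$ wherever $s>0$ and $t_0=0$.*

*Proof.* By downward induction on $I$, choose a metric on $Q$ which is a product in the collars and equals $g_I+\sum_{i\in I}g_{P_i}$ on $Q(I)\times\prod P_i$; compare [Ha 2021]. Multiply it by $R^2$, with $R$ large. On the part of $\hat Q$ where $t_i>0$ exactly for $i\in I$, use
$$R^2g_I+\sum_{i\in I}\big(dt_i^2+r(t_i)^2g_{P_i}\big).$$
Here $r=R$ near $0$, and $r$ decreases on $[0,T_1]$ to a constant $r_1$ such that $Sc(r_1^2g_{P_i})\ge\sigma$ for the finitely many $i\ge1$ that occur.

Let $\lambda_0$ increase from $1$ to $\Lambda$ on $[T_1,T_2]$, and let $\chi$ increase from $0$ to $1$ on $[T_2,T_3]$, both being constant on either side. Put
$$\lambda=\prod_{i\ge1}\lambda_0(t_i),\qquad s=1-\prod_{i\ge0}(1-\chi(t_i)).$$
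If the three intervals are long, the first two derivatives of $\log r$, $\log\lambda_0$ and $\chi$ are as small as we wish. Up to an arbitrarily small error, the scalar curvature of the warped product is then
$$\lambda^{-2}Sc(X)+\sum_{i\in I,\ i\ge1}r(t_i)^{-2}Sc(g_{P_i}).$$
All the terms are positive. The first is $\ge\sigma$ where $\lambda=1$, and one of the others is $\ge\sigma$ where $\lambda>1$. This gives (a). Since $\beta$ factors through $Q(I)$, we have $|d\beta|=O(1/R)$, and (b) and (c) follow. QED.

## 5. Proof of the Aspherical Descent Theorem

Replace $K$ by the covering whose fundamental group $\Gamma$ is the image of $\pi_1(X)$. This group is torsion free, since $K$ is aspherical and finite dimensional. Then replace $K$ by a homotopy equivalent open set $B\subset\mathbb R^b$, with $b>n$.

Let $p:\tilde B\to B$ be the universal covering, with the flat metric. Let $\tilde X\to X$ be the induced connected $\Gamma$-covering, with a base point $x_0$.

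The dimension $d=b+m$ is now fixed. Choose $\rho>diam(X)$ so that $c_d/\rho^2<\varepsilon/3$. It is essential that $d$ does not depend on $\rho$.

**Step 1. Centres of mass.** Let $\mathcal R$ be the complex of probability vectors $y=(y_\gamma)_{\gamma\in\Gamma}$ such that the set $\{\gamma x_0:y_\gamma>0\}$ has diameter $\le4\rho$. The group $\Gamma$ acts on it cocompactly, and freely since it has no torsion. As $\tilde B$ is contractible, there is an equivariant map $\Psi:\mathcal R\to\tilde B$. We take it piecewise linear, hence Lipschitz on simplices for the $\ell^1$-norm.

Call $y$ *admissible at* $x\in\tilde X$ if $y_\gamma>0$ implies $dist(x,\gamma x_0)\le2\rho$. The vectors admissible at $x$ form a simplex of $\mathcal R$. One of them is $y^0(x)$, the normalisation of
$$\big((2\rho-dist(x,\gamma x_0))_+\big)_{\gamma\in\Gamma}.$$
The equivariant map $\Psi\circ y^0$ descends to a Lipschitz map $X\to B$ homotopic to $A$. We rename it $A$.

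**Step 2. The parameter space.** Let $B_0\subset B$ be a compact smooth domain which contains $C=p\Psi(\mathcal R)$ in its interior. Let $z\in H_{b-n+m}(B_0,\partial B_0)$ be dual to $h|_{B_0}$. Represent $z$ by $(Q,\beta)$ as in §4 if $m=2$. If $m>2$, represent a positive multiple of $z$ with $\partial_0Q$ as the only face.

For $m=2$ and $i\ge1$ we have $\dim(X\times Q(i))\le b-1$. So, after a small generic translation of $\beta$ in $\mathbb R^b$, the set $\beta(\partial Q)$ misses $A(X)$. Fix $\varrho>0$ such that $10\varrho$ is less than each of
$$dist(A(X),\beta(\partial Q)),\qquad dist(C,\beta(\partial_0Q)),\qquad dist(C,\mathbb R^b\setminus B).$$

Let $\tilde Q\to\hat Q$ be the covering induced by $\beta$, with the lift $\tilde\beta:\tilde Q\to\tilde B$. Put
$$W=(\tilde X\times\tilde Q)/\Gamma,\qquad\mathcal E=(\tilde X\times\tilde B)/\Gamma,$$
and let $\pi:W\to\mathcal E$ be induced by $\tilde\beta$. Then $W$ is an oriented $d$-manifold which covers $X\times\hat Q$. The map $\pi$ is proper over each compact subset of $\hat Q$.

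**Step 3. A finite family of bands.** Let $\mathcal K\subset\mathcal E$ consist of the points $[x,\tilde b]$ such that $dist(\Psi(y),\tilde b)\le2\varrho$ for some $y$ admissible at $x$. It is compact.

Choose concentric open balls $O^-_\alpha\Subset O_\alpha\subset\tilde B$, $\alpha=1,\dots,J$, with each $O_\alpha$ projecting injectively to $B$. Then the products
$$U_\alpha=B(x_0,2\rho)\times O_\alpha,\qquad U^-_\alpha=B(x_0,\rho)\times O^-_\alpha$$
embed in $\mathcal E$. Since $\rho>diam(X)$, we can arrange that $\mathcal U=\bigcup U^-_\alpha$ contains $\mathcal K$.

On the preimage of $U_\alpha$ in $\tilde X\times\tilde B$, define the *label* $\ell_\alpha(x,\tilde b)\in\Gamma$ by $\tilde b\in\ell_\alpha O_\alpha$. It is locally constant and equivariant, and $dist(x,\ell_\alpha x_0)<2\rho$.

Now apply the Collar Lemma with a small $\delta<\varepsilon/3$ and a large $\Lambda$, and lift the metric to $W$. Put
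$$E_\alpha=\pi^{-1}\big(\overline{U^-_\alpha}\big)\cap\overline{\{s<1\}},\qquad E'_\alpha=W\setminus\pi^{-1}(U_\alpha).$$
The set $E_\alpha$ is compact. Along a path from $E_\alpha$ to $E'_\alpha$, either $x$ moves by $\rho$, or $\tilde\beta$ goes from $\overline{O^-_\alpha}$ out of $O_\alpha$. So $dist(E_\alpha,E'_\alpha)\ge\rho$ if $\delta$ is small.

The Widening Lemma gives a larger metric $g'$ on $W$ in which these distances are $\ge L$, for any prescribed $L$, and a function $\varphi=-t$ with
$$S(g',\varphi)\ge\sigma-2\varepsilon/3 .$$
The projection $(W,g')\to X$ is 1-Lipschitz.

**Step 4. A slowly varying map.** The functions $u_\alpha=(1-dist_{g'}(\cdot,E_\alpha)/L)_+$ are $1/L$-Lipschitz and vanish on $E'_\alpha$. Their sum is $\ge1$ on $\pi^{-1}(\mathcal U)\cap\overline{\{s<1\}}$. Write $e_\gamma$ for the vertices of $\mathcal R$. Over $\pi^{-1}(\mathcal U)$ we then have the equivariant admissible vector
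$$y=(1-s)\,\frac{\sum_\alpha u_\alpha e_{\ell_\alpha}}{\sum_\alpha u_\alpha}+s\,y^0,$$
where the first term is read as zero for $s=1$. Define
$$Y=\{dist(\Psi(y),\tilde\beta)<2\varrho\}\subset\pi^{-1}(\mathcal U),\qquad G=\frac{p\Psi(y)-\beta}\varrho:Y\to\mathbb R^b .$$

*Compactness.* The set $\{|G|\le1\}$ is a closed subset of $\pi^{-1}(\mathcal K)$. It misses $\{s=1\}$, since there $p\Psi(y)\in A(X)$ and $\beta\in\beta(\partial Q)$. Hence it is compact. It also misses the collar of $\partial_0Q$, by the choice of $\varrho$.

*The differential.* By (b) and (c) of the Collar Lemma, on this set
$$|dG|_{g'}\le C_1\Big(\frac JL+\frac1\Lambda+\delta\Big).$$
Here $C_1$ and $J$ depend only on choices made before $\delta$, $\Lambda$ and $L$. So we can make $|dG|_{g'}$ as small as we like.

*The homology class.* Deform $y$ linearly to $y^0$. All the vectors on the way are admissible, and the homotopy is stationary where $s=1$. By the argument just given, the sets $\{|G|\le1\}$ form a compact family. So the image of $[G]$ in $H_m(W)$ does not change.

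For $y=y^0$, the covering $W\to X\times\hat Q$ identifies $Y$ with $\{(x,q):|A(x)-\beta(q)|<2\varrho\}$, and $G=(A-\beta)/\varrho$. The image of $[G]$ in $H_m(X)$ is thus the intersection of $A$ with the cycle $\beta(Q)$, whose boundary and singularities miss $A(X)$. Up to sign, this is $A^\perp(h)$, or the chosen multiple of it.

**Step 5.** Apply the Cubical Descent Theorem to $(Y,g',\varphi,G)$, with $|dG|$ so small that the loss of curvature is below $\varepsilon/3$. We get $\Sigma\subset W$ with $S\ge\sigma-\varepsilon$ in a metric $g_\Sigma\ge g'|_\Sigma$. Its projection $f$ to $X$ is 1-Lipschitz and, for a suitable orientation, represents the required class. Finally, (2) gives (1). QED.

## 6. Small Spheres and Extremal Manifolds

*Proof of the $\frac{8\pi}\sigma$-Inequality.* Take $m=2$ and $\varepsilon<\sigma$. Put $\psi=1$ on a component $\Sigma_i$ of $\Sigma$ and $\psi=0$ on the others. By (1) and Gauss–Bonnet,
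$$(\sigma-\varepsilon)\,area(\Sigma_i)\le4\pi\chi(\Sigma_i).$$
So $\Sigma_i$ is a sphere, and $c_i=f_*[\Sigma_i]$ has $area(c_i)\le8\pi/(\sigma-\varepsilon)$.

A bound on $area(c)$ bounds the integrals over $c$ of a basis of harmonic 2-forms, and the torsion of $H_2(X)$ is finite. Hence only finitely many classes have $area(c)\le16\pi/\sigma$. For small $\varepsilon$, it follows that $area(c_i)\le8\pi/\sigma$. QED.

*Proof of Rigidity.* Suppose some metric $g_1\ge g_X$ has $\lambda_1=\lambda_1(-2\Delta+Sc(g_1))>\sigma$, with first eigenfunction $u>0$. The metric $g_1+u^2d\theta^2$ on $X\times S^1$ has $Sc=\lambda_1$. Apply the inequality to the map $X\times S^1\to K\times S^1$ and the class $h\times[S^1]$, and project to $X$. Then $A^\perp(h)$ is a sum of classes with $area\le8\pi/\lambda_1<8\pi/\sigma$, contrary to the assumption.

So there is no such $g_1$. Taking $g_1=g_X$ shows that $Sc(X)\equiv\sigma$. Next, take $g_1=g_X+s\,\omega\otimes\omega$ for a 1-form $\omega$. At $s=0$ the first eigenfunction is constant, so
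$$\frac{d\lambda_1}{ds}\Big|_{s=0}=-\frac1{vol(X)}\int_XRic(\omega,\omega).$$
This cannot be positive for any $\omega$. Hence $Ric\ge0$.

By the Cheeger–Gromoll theorem [CG 1971], the universal covering of $X$ splits isometrically as $F\times\mathbb R^l$, where $F$ is compact and simply connected, and $\pi_1(X)$ is virtually $\mathbb Z^l$. The image $\Gamma$ of $\pi_1(X)$ in $\pi_1(K)$ is torsion free and virtually Abelian of rank $\le l$, so it has cohomological dimension $\le l$.

The class $A^*(h)$ is non-zero and comes from $H^{n-2}(\Gamma)$, so $l\ge n-2$. Since $Sc>0$, we have $\dim F\ge2$. Thus $F$ is a 2-sphere with $Sc\equiv\sigma$. QED.

*Proof of the Area Bounds without Spin.* Let $\sigma=\min Sc(X)$, which we may assume positive, and let $h$ be the fundamental class of $N$. Then $F_*A^\perp(h)\ne0$ in $H_m(S^m)$.

For $m=2$, each class with $F_*c\ne0$ has $area(c)\ge4\pi$. The inequality gives $\sigma\le2$, and Rigidity applies if $\sigma=2$.

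For $m=3$, some component $\Sigma_i$ of $\Sigma$ has an area non-increasing map $F\circ f$ of non-zero degree to $S^3$. An oriented 3-manifold is spin. The spectral flow proof of Llarull's theorem [LSW 2024] provides a non-zero twisted harmonic spinor $\phi$ on $\Sigma_i$, for a connection whose curvature term in the Lichnerowicz formula is $\ge-6/4$. The refined Kato inequality $|\nabla\phi|^2\ge\frac32|\nabla|\phi||^2$ [CGH 2000] gives
$$\int6\,|\nabla|\phi||^2+(Sc-6)|\phi|^2\le0 .$$
The coefficient in (1) is $16/3<6$. Hence $\sigma-\varepsilon\le6$ for every $\varepsilon>0$. QED.

## 7. Two Problems

**Problem 1.** Does $[\circ\le\frac{8\pi}\sigma]$ hold for all aspherical $K$ with torsion free fundamental group? Apart from excluding torsion, finite dimensionality served only to make the constant $c_d$ in §5 independent of $\rho$.

**Problem 2.** Do the Area Bounds without Spin hold for $S^m\times N$ with $m\ge4$? For $m\le6$, the Aspherical Descent Theorem reduces this to $N=\{point\}$, with (1) in place of the pointwise curvature bound. That case is Gromov's question on area decreasing maps from non-spin manifolds.
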